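\documentclass[leqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sets that are minimal for conformal dimension are ruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

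\begin{abstract}
We prove a converse to the theorem of Tyson and Bishop--Tyson that products with an interval are minimal for conformal dimension. Let $E\subset\R^n$ be any bounded minimal set of Hausdorff dimension $d>0$. Then some weak tangent of $E$ contains a product $F\times\R$ of positive $d$-measure. Moreover, at each point of a subset of dimension $d$, the set $E$ nearly contains a line segment along a set of scales of upper density close to $1$. If a set fails either condition, its dimension is lowered by quasiconformal homeomorphisms of $\R^n$ with dilatation arbitrarily close to $1$. As consequences, we characterize the minimal self-similar sets with the open set condition, and we lower the dimensions of the Sierpi\'nski carpet, the Menger sponge and the trace of Brownian motion in $\R^3$ by maps of the ambient space. The maps are obtained by duality from an estimate for divergence-free matrix-valued measures.
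\end{abstract}

\maketitle

\section{Introduction}

Pansu \cite{Pan} defined the \textit{conformal dimension} of a metric space $X$ as the infimum of the Hausdorff dimensions of the spaces quasisymmetrically equivalent to $X$. The space is \textit{minimal} if this infimum equals $\dim_H X$. We refer to \cite{MT} and to the recent survey \cite{Tys26} for background.

The model minimal set is a product $F\times[0,1]$ with $F\subset\R^{n-1}$ compact; its minimality is due to Tyson \cite{Tys} and Bishop--Tyson \cite{BT}. The criteria of Hakobyan \cite{Hak} and Binder--Hakobyan--Li \cite{BHL} extend this to sets that resemble products, such as the graph of Brownian motion. Romney \cite{Rom} showed that resemblance at the level of the dimensions of slices is not enough. Behind all this work is the problem of recognizing minimal sets, and in particular the question of whether product structure is the only cause of minimality.

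For subsets of $\R^n$ there is a second problem, raised in \cite[Remark 1.4]{Rom} for the graphs constructed there: can the dimension be lowered by a quasiconformal homeomorphism of $\R^n$, rather than by a map to an abstract metric space? Kovalev \cite{Kov} showed that it can when the dimension lies in $(0,1)$, and Tyson--Wu \cite{TW} treated the Sierpi\'nski gasket and related sets. The introduction of \cite{BHL} records the question as open for the standard Sierpi\'nski carpet.

In this paper, we show that every minimal set in $\R^n$ has product structure at small scales, and that ambient maps close to the identity already detect its absence. Throughout, $n\ge2$. Call a bounded set $E\subset\R^n$ \textit{compressible} if there is $c>0$ such that, for every $K>1$ sufficiently close to $1$, some $K$-quasiconformal map $f\colon\R^n\to\R^n$ satisfies
\[\dim_H f(E)\le\dim_H E-c\log K.\]
A compressible set is not minimal. In the plane, the linear rate is the fastest allowed by Astala's theorem \cite{Ast}.

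A \textit{cylinder} is a nonempty closed union of parallel lines. A \textit{weak tangent} of $E$ is a local Hausdorff limit of sets $(\overline E-x_i)/r_i$ with $x_i\in E$ and $r_i\to0$. To measure how far $E$ is from containing a segment centered at $x$, put
\[\lambda_E(x,r)=\min_{|e|=1}\max_{|s|\le r}\frac{\dist(x+se,E)}{r},\qquad N_\eps(x,k)=\#\{1\le j\le k:\lambda_E(x,2^{-j})>\eps\}.\]

\begin{thm}\label{thm:main}
Let $E\subset\R^n$ be a bounded set with $d=\dim_H E>0$. If $E$ is minimal, or merely not compressible, then the following hold.
\begin{itemize}
\item[(1)] Some weak tangent of $E$ contains a cylinder of positive $\cH^d$-measure.
\item[(2)] For every $\eps>0$, the set of $x\in E$ with $\liminf_{k}N_\eps(x,k)/k<\eps$ has dimension $d$.
\end{itemize}
\end{thm}

For self-similar sets this answers both questions. Call a compact set $E$ \textit{locally self-similar} if there is $C$ such that, for all $x\in E$ and $0<r\le1$, the set $r^{-1}(E\cap\overline B(x,r))$ is a union of at most $C$ compact sets that each admit a $C$-bi-Lipschitz embedding into $E$. Examples are self-similar sets with the open set condition, Julia sets of hyperbolic rational maps, and limit sets of convex cocompact Kleinian groups.

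\begin{thm}\label{thm:ss}
For a locally self-similar set $E\subset\R^n$ of dimension $d>0$, the following are equivalent.
\begin{itemize}
\item[(a)] $E$ is minimal for conformal dimension.
\item[(b)] No quasiconformal homeomorphism of $\R^n$ lowers the dimension of $E$.
\item[(c)] $E$ is not compressible.
\item[(d)] $E$ contains a bi-Lipschitz copy of $F\times[0,1]$, where $F\subset\R^{n-1}$ is a nonempty compact set of dimension $d-1$.
\end{itemize}
\end{thm}

The first part of the next statement answers the question from \cite{BHL} mentioned above. A set has \textit{bounded turning} if any two of its points $x,y$ lie in a subcontinuum of diameter at most $C|x-y|$.

\begin{cor}\label{cor:ex}
The following sets are compressible:
\begin{itemize}
\item[(1)] every compact Ahlfors $d$-regular set of bounded turning with $1<d<2$, and in particular the Sierpi\'nski carpet in $\R^2$;
\item[(2)] the Menger sponge in $\R^3$;
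\item[(3)] every limit set $E\subset\R^n$ of a non-elementary convex cocompact Kleinian group, unless $E$ is a round sphere of some dimension.
\end{itemize}
\end{cor}

Random sets often have all of $\R^n$ as a weak tangent, and for them the useful part of Theorem \ref{thm:main} is (2). The following contrasts with the minimality of the Brownian graph.

\begin{thm}\label{thm:bm}
Let $B$ be Brownian motion in $\R^n$, $n\ge3$. Almost surely, every subset of $B([0,1])$ of positive dimension is compressible. In particular, the Brownian trace in $\R^3$ is not minimal.
\end{thm}

We now recall the two classes of maps. A homeomorphism $g\colon X\to Y$ is \textit{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$, the control function, such that $d_X(x,y)\le s\,d_X(x,z)$ implies $d_Y(g(x),g(y))\le\eta(s)\,d_Y(g(x),g(z))$. A homeomorphism $f$ of $\R^n$ is \textit{$K$-quasiconformal} if $f\in W^{1,n}_{\rm loc}$ and $\|Df\|^n\le K\det Df$ almost everywhere; such maps are quasisymmetric. The counterexamples in \cite{Rom} come from quasisymmetric changes of the metric on a square. To first order, every deformation of this kind can be matched inside $\R^n$.

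\begin{thm}\label{thm:first}
For each $\delta\in(0,1)$ there are $t_0,C>0$, depending only on $n$ and $\delta$, with the following property. Let $0<t\le t_0$, and let $g\colon[0,1]^n\to Y$ be quasisymmetric with control function $e^t\max\{s^{1+t},s^{1-t}\}$. Then there is an $e^{Ct}$-quasiconformal map $f\colon\R^n\to\R^n$ such that $f\circ g^{-1}$ is H\"older continuous with exponent $1-\delta t$. In particular, $\dim_H f(E)\le(1-\delta t)^{-1}\dim_H g(E)$ for all $E\subset[0,1]^n$.
\end{thm}

All these results come from one existence theorem. An \textit{$m$-progression of step $r$} is a sequence $x_1,\dots,x_m$ such that $|x_i-a-ire|\le r/4$ for all $i$, for some $a\in\R^n$ and some unit vector $e$. The triangle inequality prevents a map from shrinking all the pieces of a segment relative to the whole. The theorem says that, to first order, there is no other obstruction to shrinking.

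\begin{thm}\label{thm:qc}
Let $m\ge2$ and $\delta\in(0,1)$. There are $\tau_0,C>0$, depending only on $n,m,\delta$, with the following property. Let $E\subset\R^n$ be bounded, and for $j\ge1$ let $\varphi_j\colon E\to[-1,1]$ satisfy
\begin{equation}\label{eq:prog}
\varphi_j(x_1)+\dots+\varphi_j(x_m)\le0\quad\text{for every $m$-progression of step $2^{-j}$ in $E$.}
\end{equation}
Then for each $\tau\in(0,\tau_0]$ there are an $e^{C\tau}$-quasiconformal map $f\colon\R^n\to\R^n$ and a constant $C'$ such that, for all $x\in E$ and $k\ge1$,
\[\diam f(B(x,2^{-k}))\le C'\,2^{-k-\tau(\varphi_1(x)+\dots+\varphi_k(x)-\delta k)}.\]
\end{thm}

The difficulty is that perturbing at every scale normally makes the dilatation accumulate. We avoid constructing the perturbations explicitly. In Section \ref{sec:field}, we obtain a suitable vector field from the Hahn--Banach theorem. The dual obstruction is a divergence-free matrix-valued measure with positive trace. Its mass bounds the average number of scales at which the trace is far from being invariant in some direction. This is a quantitative relative of the theorems of Alberti \cite{Alb} and De Philippis--Rindler \cite{DPR}, which suggested the approach. In Section \ref{sec:map}, we integrate the vector fields to prove Theorem \ref{thm:qc}. Quasiconformal flows go back to Reimann \cite{Rei}, and the idea of re-adapting the field as the map evolves is taken from Bonk--Heinonen--Saksman \cite{BHS}. The remaining results are deduced in Section \ref{sec:proof}.

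\begin{rem}
The closest earlier results concern Ahlfors regular sets. Keith--Laakso \cite{KL} proved that an Ahlfors regular space that is minimal for conformal Assouad dimension has a weak tangent with a curve family of positive modulus. David--Eriksson-Bique \cite{DE} showed that, in $\R^n$, such a family forces a tangent to split off a line. These results give conclusion (1) of Theorem \ref{thm:main} for Ahlfors regular sets that are minimal under all quasisymmetric maps. They do not produce maps of $\R^n$. Among random spaces, Rossi--Suomala \cite{RS} proved that fractal percolation is not minimal, and Miller--Tian \cite{MiT1,MiT2} computed the conformal dimensions of the Brownian sphere and tree.
\end{rem}

Without self-similarity, the conditions in Theorem \ref{thm:main} are not sufficient for minimality.

\begin{exm}
By a theorem of Tukia \cite{Tuk}, there is a compact set $E\subset\R$ of positive length that is not minimal. At every density point $x$ we have $\lambda_E(x,r)\to0$ as $r\to0$, and the blow-up of $E$ at $x$ is a line. Thus (1) and (2) both hold.
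\end{exm}

The graphs in \cite{Rom} are built on a similar principle, and we do not decide whether an ambient map lowers their dimension. Our method also gives no lower bounds for conformal dimension, which leaves the following.

\begin{ques}
Is the conformal dimension of the Brownian trace in $\R^3$ equal to $1$?
\end{ques}

\section{Constructing the vector field}\label{sec:field}

We work on the torus $\T=\R^n/4\Z^n$ and identify functions and measures on $\T$ with periodic ones on $\R^n$. The total variation of a measure on $\T$ is written $\|\cdot\|$, and $[x]$ is the unit mass at $x$. For a matrix, $|\cdot|$ is the Hilbert--Schmidt norm. The heat semigroup $P_s$ is convolution with $p_s(x)=(4\pi s)^{-n/2}e^{-|x|^2/4s}$. Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $n$ unless stated otherwise. For a vector field $v$, set
\[Sv=\tfrac12(Dv+Dv^{T})-\tfrac1n(\dv v)I.\]

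A function $\varphi\colon\R^n\to[-1,1]$ is \textit{balanced at scale $\rho$} if it is $(16/\rho)$-Lipschitz and $\int_J\varphi\,d\cH^1\le2\rho$ for every line segment $J$, of any length. A continuous function $\psi\colon\T\times(0,1]\to[-1,1]$ is \textit{$(\delta,R)$-admissible} if, for every $\rho\in(0,1]$ and every ball of radius $R\rho$ in $\R^n$, we have $\psi(\cdot,\rho)\le\varphi+\delta$ on that ball for some $\varphi$ that is balanced at scale $\rho$. For such a function we write
\[\Psi(x,\rho)=\int_\rho^1\psi(x,r)\,\frac{dr}{r}.\]
The goal of this section is the following infinitesimal form of Theorem \ref{thm:qc}.

\begin{prop}\label{prop:field}
For each $\delta\in(0,1)$ there are $R,A\ge2$, depending only on $n$ and $\delta$, with the following property. If $\psi$ is $(\delta,R)$-admissible and $\rho_0\in(0,1)$, then there is a smooth periodic vector field $v$ with $\|Sv\|_\infty\le A$ and $\|Dv\|_\infty\le A\log(e/\rho_0)$ such that
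\[\frac{\langle v(y)-v(x),y-x\rangle}{|y-x|^2}\le-\Psi(x,\rho)+3\delta\log\frac1\rho+A\qquad\text{whenever }\rho=|x-y|\in[\rho_0,1].\]
\end{prop}

We begin with standard estimates. Write $\Theta_v(x,\rho)=\frac1nP_{\rho^2}(\dv v)(x)$.

\begin{lemm}\label{lemm:zyg}
Let $v$ be smooth and periodic with $\|Sv\|_\infty\le1$. Then
\begin{itemize}
\item[(a)] $\rho|\nabla_x\Theta_v|+\rho|\partial_\rho\Theta_v|\lesssim1$;
\item[(b)] $\|DP_{\rho^2}v\|_\infty\lesssim\log(e/\rho)$ for $0<\rho\le1$;
\item[(c)] $|y-x|^{-2}\langle v(y)-v(x),y-x\rangle=\Theta_v(x,|x-y|)+O(1)$ for $x\ne y$.
\end{itemize}
\end{lemm}

\begin{proof}
The Fourier coefficients satisfy
\[\widehat{Sv}(\xi)\,\xi=i\big(\tfrac12|\xi|^2I+(\tfrac12-\tfrac1n)\xi\xi^T\big)\widehat v(\xi),\]
and the matrix in parentheses is positive definite for $\xi\neq0$. Hence $D^2P_sv=\kappa_s*Sv$, where $\widehat{\kappa_s}(\xi)=a(\xi)e^{-s|\xi|^2}$ and $a$ is homogeneous of degree $1$ and smooth away from $0$. Such a kernel satisfies $|\kappa_1(x)|\lesssim(1+|x|)^{-n-1}$. Scaling gives $\|D^2P_sv\|_\infty\lesssim s^{-1/2}$, and the semigroup property then gives $\|D^3P_sv\|_\infty\lesssim s^{-1}$.

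These bounds and the heat equation imply (a). They also imply (b), since $DP_1v$ has mean zero and is therefore bounded. Finally, $\|v-P_{\rho^2}v\|_\infty\lesssim\rho$. For $\rho=|x-y|$, Taylor's formula thus gives $v(y)-v(x)=DP_{\rho^2}v(x)(y-x)+O(\rho)$. The symmetric part of $DP_{\rho^2}v(x)$ is $\Theta_v(x,\rho)I+O(1)$, and (c) follows.
\end{proof}

The next lemma says that an admissible function cannot have a large integral against a measure that is nearly invariant along a slowly varying direction.

\begin{lemm}\label{lemm:local}
For each $\delta\in(0,1)$ there are $R\ge2$ and $A_0$, depending only on $n$ and $\delta$, with the following property. Let $\psi$ be $(\delta,R)$-admissible, let $\mu$ be a finite positive measure on $\T$, and let $M$ be a smooth matrix field on $\T$ with $|M|=1$. For $\rho\in(0,1]$ and $u=P_{\rho^2}\mu$,
\[\int_\T\psi(\cdot,\rho)\,d\mu\le2\delta\|\mu\|+A_0\,\rho\int_\T\big(u|\nabla M|+|M\nabla u|\big).\]
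\end{lemm}

\begin{proof}
Let $\chi(y)=(1-|y|/R)_+$ and $\omega(y)=(1+|y|/R)^{-n-1}$. The number $\gamma=\delta\int\chi/\int\omega$ does not depend on $R$. Fix $R\ge2$ with $R>3^{n+1}/\gamma$. We claim that there is $A'$ such that
\begin{equation}\label{eq:local}
\int\varphi\chi\,d\mu\le\gamma\int\omega\,d\mu+A'\int_{B(0,1)}\big(u|\nabla M|+|M\nabla u|\big),\qquad u=P_1\mu,
\end{equation}
for every $\varphi$ balanced at scale $1$, every positive measure $\mu$ on $\R^n$ with $\int\omega\,d\mu<\infty$, and every smooth $M$ with $|M|=1$.

Suppose that \eqref{eq:local} fails with $A'=i$ for $\varphi_i,\mu_i,M_i$, normalized so that $\int\omega\,d\mu_i=1$. The left sides are bounded, so the integrals over $B(0,1)$ tend to $0$. After passing to a subsequence, $\varphi_i$ converges locally uniformly to a function $\varphi$ balanced at scale $1$, and $\mu_i$ converges vaguely to a measure $\mu$ with
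\[\int\omega\,d\mu\le1,\qquad\int\varphi\chi\,d\mu\ge\gamma.\]
In particular, $\mu\ne0$. The Gaussian and its derivatives decay faster than $\omega$, so $P_1\mu_i\to u=P_1\mu>0$ in $C^1(\overline B(0,1))$. It follows that $\nabla M_i\to0$ in $L^1(B(0,1))$. By the Poincar\'e inequality, a subsequence of $M_i$ converges in $L^1(B(0,1))$ to a constant matrix $M$ with $|M|=1$, and $M\nabla u=0$ on $B(0,1)$.

Let $e$ be a nonzero row of $M$. Since $u$ is real analytic, $\partial_eu=0$ on $\R^n$. Since $P_1$ is injective on tempered distributions, $\partial_e\mu=0$. Thus $\mu$ is an integral of length measures on lines parallel to $e$. If such a line $\ell$ meets $B(0,R)$, then
\[\int_\ell\varphi\chi=\int_0^1\int_{\ell\cap\{\chi>s\}}\varphi\,d\cH^1\,ds\le2,\qquad\int_\ell\omega\ge2R\cdot3^{-n-1}.\]
Other lines do not contribute to $\int\varphi\chi\,d\mu$. Hence $\gamma\le3^{n+1}/R$, a contradiction. This proves \eqref{eq:local}.

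Now rescale \eqref{eq:local} by $\rho$, center it at $z$, and use a balanced $\varphi$ with $\psi(\cdot,\rho)-\delta\le\varphi$ on $B(z,R\rho)$. We obtain
\[\int(\psi(y,\rho)-\delta)\chi\Big(\frac{y-z}\rho\Big)d\mu(y)\le\gamma\int\omega\Big(\frac{y-z}\rho\Big)d\mu(y)+A'\rho\int_{B(z,\rho)}\big(u|\nabla M|+|M\nabla u|\big).\]
Integrating over $z\in\T$ and dividing by $\rho^n\int\chi$ proves the lemma.
\end{proof}

Fix $\delta$, and let $R$ be as in Lemma \ref{lemm:local}. The following is the central estimate of the paper. The point is that $A_1$ does not depend on the number of scales involved.

\begin{lemm}\label{lemm:dual}
There is $A_1=A_1(n,\delta)$ with the following property. Let $\psi$ be $(\delta,R)$-admissible. Let $(x_a,\rho_a)$ be finitely many points of $\T\times(0,1]$, let $\theta_a>0$, and put $\nu=\sum_a\theta_aP_{\rho_a^2}[x_a]$. If $T$ is a measure on $\T$ with values in the symmetric matrices, $\dv T=0$ and $\tr T=n\nu$, then
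\[\sum_a\theta_a\Big(\Psi(x_a,\rho_a)-3\delta\log\frac1{\rho_a}\Big)\le A_1\|T\|.\]
\end{lemm}

\begin{proof}
Let $s_0=\min_a\rho_a^2$. For $s\in[s_0,1]$ define
\[U=|P_sT|,\qquad M=\frac{P_sT}{U},\qquad\mu_s=\sum_{\rho_a^2\le s}\theta_a[x_a],\qquad u=P_s\mu_s.\]
The trace of $P_sT$ is strictly positive, so $U$ and $M$ are smooth. Since $p_s\le2^{n/2}p_{s+s'}$ for $0\le s'\le s$, we have $0<u\le2^{n/2}P_s\nu\lesssim U$. Put $w=\sqrt{uU}$ and $h=\log(u/U)$, so that $u\lesssim w\lesssim U$.

Take the inner product of the heat equation for $UM$ with $M$. Since $|M|=1$, this gives
\[(\partial_s-\Delta)U=-U|\nabla M|^2.\]
Also $\int_\T U\le\|T\|$ for every $s$. Therefore
\begin{equation}\label{eq:M}
\int_{s_0}^1\int_\T U|\nabla M|^2\,dx\,ds\le\|T\|.
\end{equation}
Between consecutive times $\rho_a^2$, the function $u$ solves the heat equation, and so
\begin{align*}
\frac{(\partial_s-\Delta)w}{w}&=\tfrac12\big(|\nabla\log u|^2+|\nabla\log U|^2-|\nabla M|^2\big)-\tfrac14|\nabla\log u+\nabla\log U|^2\\
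&=\tfrac14|\nabla h|^2-\tfrac12|\nabla M|^2.
\end{align*}
At the times $\rho_a^2$, the function $w$ jumps upward. Integrating and using \eqref{eq:M}, we get
\begin{equation}\label{eq:h}
\frac14\int_{s_0}^1\int_\T w|\nabla h|^2\le\int_\T w(\cdot,1)+\frac12\int_{s_0}^1\int_\T w|\nabla M|^2\lesssim\|T\|.
\end{equation}

We now use the equation $\dv T=0$. It gives $M\nabla U=-U\dv M$, and hence
\[M\nabla u=u\,(M\nabla h-\dv M).\]
Apply Lemma \ref{lemm:local} to $\mu_s$ with $\rho=\sqrt s$, followed by the inequality between the arithmetic and geometric means. Since $\int_\T u=\|\mu_s\|$, the result is
\[\int\psi(\cdot,\sqrt s)\,d\mu_s\le3\delta\|\mu_s\|+C(n,\delta)\,s\int_\T u\big(|\nabla M|^2+|\nabla h|^2\big).\]
Integrate this over $[s_0,1]$ with respect to $ds/(2s)$. The left side becomes $\sum_a\theta_a\Psi(x_a,\rho_a)$, and the first term on the right becomes $3\delta\sum_a\theta_a\log(1/\rho_a)$. By \eqref{eq:M} and \eqref{eq:h}, the last term contributes at most $A_1\|T\|$.
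\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:field}]
Let $G(x,\rho)=\Psi(x,\rho)-3\delta\log(1/\rho)$. Choose finitely many points $(x_a,\rho_a)$ in $\T\times[\rho_0,1]$ such that for every $(x,\rho)$ in this set there is an index $a$ with
\[\dist(x,x_a)\le\rho_0,\qquad|\log(\rho/\rho_a)|\le1,\qquad|G(x,\rho)-G(x_a,\rho_a)|\le1.\]
Let $V$ be the convex set of smooth periodic fields with $\|Sv\|_\infty\le nA_1$. We claim that some $v\in V$ satisfies
\begin{equation}\label{eq:finite}
\Theta_v(x_a,\rho_a)+G(x_a,\rho_a)<nA_1+1\qquad\text{for all }a.
\end{equation}

If not, the vectors formed by the left sides make up a convex set that misses an open orthant. Separating the two gives weights $\theta_a\ge0$ with sum $1$ such that, for $\nu=\sum_a\theta_aP_{\rho_a^2}[x_a]$,
\[\frac1n\int_\T\nu\dv v+\sum_a\theta_aG(x_a,\rho_a)\ge nA_1+1\qquad\text{for all }v\in V.\]
Since $V=-V$, the number $b=\sup\{|\int_\T\nu\dv v|:\|Sv\|_\infty\le1\}$ is finite, and
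\begin{equation}\label{eq:sep}
\sum_a\theta_aG(x_a,\rho_a)\ge A_1(n+b)+1.
\end{equation}
The functional $Sv\mapsto\int_\T\nu\dv v$ is well defined and has norm $b$. By the Hahn--Banach and Riesz theorems, there is a measure $\sigma$ with values in the trace-free symmetric matrices such that $\|\sigma\|\le b$ and
\[\int_\T\nu\dv v=\int_\T\langle Sv,d\sigma\rangle=\int_\T\langle Dv,d\sigma\rangle\]
for all smooth periodic $v$. Thus $T=\nu I-\sigma$ is divergence free, $\tr T=n\nu$, and $\|T\|\le\sqrt n+b$. Lemma \ref{lemm:dual} now contradicts \eqref{eq:sep}. This proves the claim.

Let $v\in V$ satisfy \eqref{eq:finite}, and put $\widetilde v=P_{\rho_0^2}v$. Then $\widetilde v\in V$ and $\Theta_{\widetilde v}(x,\rho)=\Theta_v(x,(\rho^2+\rho_0^2)^{1/2})$. By Lemma \ref{lemm:zyg}(a), we have $\Theta_{\widetilde v}+G\le C(n,\delta)$ on $\T\times[\rho_0,1]$. Parts (b) and (c) of that lemma show that $\widetilde v$ has the required properties.
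\end{proof}

\section{Constructing the quasiconformal map}\label{sec:map}

In this section we prove Theorem \ref{thm:qc}. Let $m,\delta,E$ and $\varphi_j$ be as in its statement, and put $\delta'=\delta/(4m)$.

We first replace the $\varphi_j$ by balanced functions. After scaling by a power of $2$ and shifting the index $j$, we may assume that $\diam E\le1$. Changing finitely many of the $\varphi_j$ affects only the constant $C'$. We therefore set $\varphi_j^*=0$ for all integers $j$ with $m2^{-j}>1$.

For the remaining $j$, extend $\varphi_j$ periodically to $E+4\Z^n$, and let it equal $-m$ elsewhere. An $m$-progression of step $2^{-j}$ meets at most one translate of $E$. Hence \eqref{eq:prog} now holds for all such progressions in $\R^n$. Define
\[\varphi_j^*(y)=\frac1m\sup_{z\in\R^n}\big(\varphi_j(z)-4(m+1)2^j|y-z|\big).\]
This function is periodic and $8\cdot2^j$-Lipschitz, takes values in $[-1,1/m]$, and satisfies $\varphi_j^*\ge\varphi_j/m$. The supremum may be restricted to $|y-z|\le2^{-j}/4$. It follows that $\sum_{i=1}^m\varphi_j^*(a+i2^{-j}e)\le0$ for all $a$ and all unit vectors $e$. Thus the integral of $\varphi_j^*$ over a segment of length $m2^{-j}$ is nonpositive, and its integral over an arbitrary segment is at most $2^{-j}$.

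Interpolate between the scales by setting
\[\varphi(x,2^{-j-\theta})=(1-\theta)\varphi_j^*(x)+\theta\varphi_{j+1}^*(x)\quad(j\in\Z,\ 0\le\theta\le1),\qquad\Phi(x,r)=\int_r^\infty\varphi(x,s)\,\frac{ds}s.\]
Then $\varphi(\cdot,r)$ is balanced at scale $r$ and vanishes for $r\ge1$, and $|\varphi(x,r)-\varphi(x,r')|\le3|\log(r/r')|$. Moreover,
\begin{equation}\label{eq:Phi}
\Phi(x,2^{-k})\ge\frac{\log2}{m}\sum_{j=1}^k\varphi_j(x)-C(m)\qquad(x\in E,\ k\ge1).
\end{equation}

Call a homeomorphism $g$ of $\R^n$ \textit{periodic} if $g-\mathrm{id}$ is periodic. The next lemma provides a vector field adapted to any periodic map of small dilatation.

\begin{lemm}\label{lemm:transport}
There are $K_0>1$ and $A\ge1$, depending only on $n$ and $\delta'$, with the following property. For every periodic $K_0$-quasiconformal map $g$ and every $r_0\in(0,1/2)$, there is a smooth periodic field $v$ with $\|Sv\|_\infty\le A$ and $\|Dv\|_\infty\le A\log(1/r_0)$ such that
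\[\frac{\langle v(g(x'))-v(g(x)),g(x')-g(x)\rangle}{|g(x')-g(x)|^2}\le-\Phi(x,r)+4\delta'\log\frac1r+A\]
whenever $r=|x-x'|\in[r_0,1/2]$.
\end{lemm}

\begin{proof}
Let $R$ be given by Proposition \ref{prop:field} for $\delta'$, and let $\eta>0$ be small in terms of $n$ and $\delta'$. Write $G=g^{-1}$ and $\ell(y,\rho)=\max_{|z-y|=\rho}|G(z)-G(y)|$.

Normalized quasiconformal maps of $\R^n$ whose dilatations tend to $1$ subconverge to similarities. This follows from the compactness theorem \cite{Vai} and Liouville's theorem. Hence, if $K_0$ is close enough to $1$, then for all $y$ and $\rho$ there is a similarity $\Sigma$ of ratio $\ell(y,\rho)/\rho$ such that $|G-\Sigma|\le\eta\,\ell(y,\rho)$ on $\overline B(y,2R\rho)$. In particular,
\begin{equation}\label{eq:sim}
|G(z)-G(z')|=(1+O(\eta))\frac{\ell(y,\rho)}{\rho}|z-z'|\qquad\text{if }z,z'\in\overline B(y,2R\rho),\ |z-z'|\ge\rho/2.
\end{equation}
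Since $G$ is periodic and $R\ge2$, this gives $\ell(y,1)=1+O(\eta)$.

Define the continuous periodic function $\psi(y,\rho)=\varphi(G(y),\ell(y,\rho))$. For $z\in B(y,R\rho)$, the regularity of $\varphi$ and \eqref{eq:sim} give
\[\psi(z,\rho)=\varphi(\Sigma(z),\ell(y,\rho))+O(\eta).\]
As a function of $z$, the main term is balanced at scale $\rho$. Thus $\psi$ is $(\delta',R)$-admissible when $\eta$ is small.

Let $y=g(x)$. By \eqref{eq:sim}, we have $\ell(y,s)=(1+O(\eta))\ell(y,\rho)s/\rho$ for $\rho/2\le s\le\rho$. Therefore
\[\int_{\rho/2}^\rho\psi(y,s)\,\frac{ds}s=\Phi(x,\ell(y,\rho/2))-\Phi(x,\ell(y,\rho))+O(\eta).\]
Now let $r=|x-x'|\le1/2$ and $\rho=|g(x')-y|$. Then $\rho\le1$ and $r=(1+O(\eta))\ell(y,\rho)$. Summing the preceding estimates over the dyadic scales between $\rho$ and $1$ gives
\[\Psi(y,\rho)=\Phi(x,r)+O\Big(1+\eta\log\frac1\rho\Big),\qquad\log\frac1r=(1+O(\eta))\log\frac1\rho+O(1).\]
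For small $\eta$, the second relation shows that $r\ge r_0$ implies $\rho\ge\rho_0:=c(n)r_0^2$. Proposition \ref{prop:field} now supplies the required field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qc}]
Put $C=2nmA$ and $\tau_0=C^{-1}\log K_0$. Fix $\tau\in(0,\tau_0]$ and $r_0\in(0,1/2)$. Let $N$ be a large integer and $h=m\tau/N$. Define
\[g_0=\mathrm{id},\qquad g_{l+1}=(\mathrm{id}+hv_l)\circ g_l\qquad(0\le l<N),\]
where $v_l$ is the field that Lemma \ref{lemm:transport} provides for $g_l$.

We check that the lemma applies at each step. The bound on $\|Dv_l\|_\infty$ does not depend on $l$ or $N$. So for large $N$ the map $\mathrm{id}+hv_l$ is a periodic diffeomorphism, and
\[\|I+hDv_l\|\le1+\tfrac hn\dv v_l+hA+O(h^2),\qquad\det(I+hDv_l)=1+h\dv v_l+O(h^2).\]
The implied constants here may depend on $A$ and $r_0$. For large $N$, the map $\mathrm{id}+hv_l$ is therefore $e^{2nAh}$-quasiconformal. By induction, every $g_l$ has dilatation at most $e^{C\tau}\le K_0$.

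Let $r=|x-x'|\in[r_0,1/2]$. In passing from $l$ to $l+1$, the quantity $\log|g_l(x')-g_l(x)|$ changes by $h$ times the quotient in Lemma \ref{lemm:transport}, plus $O(h^2)$. Summing over $l$, we find for large $N$ that
\begin{equation}\label{eq:final}
\log\frac{|g_N(x')-g_N(x)|}{r}\le m\tau\Big(-\Phi(x,r)+4\delta'\log\frac1r+A\Big)+1.
\end{equation}

The maps $g_N-g_N(0)$ fix $4\Z^n$ pointwise and are $e^{C\tau}$-quasiconformal. Along a sequence $r_0\to0$, they converge locally uniformly to an $e^{C\tau}$-quasiconformal map $f$. This map satisfies \eqref{eq:final} for all $0<r\le1/2$. Take $r=2^{-k}$ and apply \eqref{eq:Phi}. Since $f$ is a homeomorphism, $\diam f(B(x,r))\le2\max_{|x'-x|=r}|f(x')-f(x)|$, and the theorem follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

Conclusion (2) follows from the case $\theta=\eps$ of the next lemma.

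\begin{lemm}\label{lemm:drop}
Let $E$ be bounded with $d=\dim_HE>0$. Suppose that, for some $\eps,\theta\in(0,1)$, the set
\[E_0=\{x\in E:\liminf_kN_\eps(x,k)/k<\theta\}\]
has dimension less than $d$. Then $E$ is compressible.
\end{lemm}

\begin{proof}
Choose integers $L$ and $m$ with $2^L\ge1/\eps$ and $m\theta/4\ge2^{L+1}$. Let $\varphi_j(x)=1-\theta/4$ if $\lambda_E(x,2^{L-j})>\eps$, and let $\varphi_j(x)=-\theta/4$ otherwise.

Consider an $m$-progression in $E$ with step $r=2^{-j}$ and direction $e$. If $2^L<i\le m-2^L$, then every point $x_i+se$ with $|s|\le2^Lr$ lies within distance $r$ of a point of the progression. Hence $\lambda_E(x_i,2^Lr)\le\eps$ for all but $2^{L+1}$ indices $i$, and \eqref{eq:prog} holds.

Apply Theorem \ref{thm:qc} with $\delta=\theta/4$. For every small $\tau$, we obtain an $e^{C\tau}$-quasiconformal map $f$ such that
\[\diam f(B(x,2^{-k}))\le C''\,2^{-k-\tau(N_\eps(x,k)-\theta k/2)}\qquad(x\in E,\ k\ge1).\]
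Thus $f|_E$ is H\"older continuous with exponent $1-\tau\theta/2$. At each $x\in E\setminus E_0$, the right side is at most $2^{-k(1+\tau\theta/3)}$ for all $k\ge k(x)$. Splitting $E\setminus E_0$ according to the value of $k(x)$, we conclude that
\[\dim_Hf(E)\le\max\Big\{\frac{\dim_HE_0}{1-\tau\theta/2},\ \frac d{1+\tau\theta/3}\Big\}.\]
For small $\tau$, this is at most $d-d\theta\tau/4$.
\end{proof}

For conclusion (1), we use a version of Furstenberg's construction of microsets \cite{Fur}. Dyadic cubes are half-open.

\begin{lemm}\label{lemm:count}
Let $d>0$, and suppose that no weak tangent of $E$ contains a cylinder of positive $\cH^d$-measure. Then there is $L\ge1$ such that every dyadic cube of side $r\le1$ has at most $2^{dL}/4$ dyadic subcubes of side $2^{-L}r$ containing a point $x\in E$ with $\lambda_E(x,r)\le2^{-L}$.
\end{lemm}

\begin{proof}
Suppose that for every $L$ some cube $Q_L$ violates the bound. Choose one such point in each of the subcubes, together with a direction realizing $\lambda_E$. By the pigeonhole principle, there is a set $X_L$ of these points, with $\#X_L\gtrsim L^{1-n}2^{dL}$, whose directions lie within $1/L$ of a single unit vector $e_L$.

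Let $L$ be large, and put $l=\lfloor\sqrt L\rfloor$ and $q=d-L^{-1/4}>0$. Among the dyadic subcubes $Q$ of $Q_L$ of relative generation $j\in[l,L]$, choose one that maximizes $2^{qj}\#(X_L\cap Q)$. Generation $l$ shows that the maximum is at least $2^{-nl}\#X_L$. A cube with $j>L-l$ gives at most $2^{qL+nl}$, which is smaller when $L$ is large. Hence the chosen cube has $l\le j\le L-l$.

Move a point of $X_L\cap Q$ to the origin, and rescale so that $Q$ has side $1$. Let $\mu_L$ be the normalized counting measure on the image of $X_L\cap Q$. By maximality, $\mu_L$ gives mass at most $2^{-qi}$ to each subcube of generation $i\le l$. Along a subsequence, the rescaled copies of $\overline E$ converge to a weak tangent $W$, the vectors $e_L$ converge to some $e$, and $\mu_L$ converges to a compactly supported probability measure $\mu$ with $\mu(B(y,\rho))\lesssim\rho^d$ for all $y$ and $\rho$. In particular, $\cH^d(\spt\mu)>0$.

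Each atom of $\mu_L$ is the center of a segment of length $2^{j+1}\ge2^l$ whose direction is within $1/L$ of $e_L$. This segment lies within $2^{j-L}\le2^{-l}$ of the rescaled copy of $E$. Therefore $W$ contains the cylinder $\spt\mu+\R e$, contrary to the hypothesis.
\end{proof}

Suppose now that conclusion (1) fails. Take $L$ from Lemma \ref{lemm:count}, let $\eps=2^{-L}$, and choose $\theta>0$ with $2\theta L(nL+2)\le1/2$. Define $E_0$ as in Lemma \ref{lemm:drop}. If $x\in E_0$, then for infinitely many $p$ the set
\[J=\{0\le i<p:\lambda_E(x,2^{-iL})>\eps\}\]
has at most $2\theta Lp$ elements.

Fix $p$ and such a set $J$. Passing through the generations $L$ at a time, we see that the points of $E$ with this $J$ lie in at most
\[C_E\,(2^{dL}/4)^{p-\#J}\,2^{nL\#J}\le C_E\,2^{(dL-3/2)p}\]
dyadic cubes of side $2^{-pL}$. Here $C_E$ is the number of unit dyadic cubes that meet $E$. There are at most $2^p$ choices of $J$, so $\dim_HE_0\le\max\{0,d-1/(2L)\}<d$. By Lemma \ref{lemm:drop}, the set $E$ is compressible. This completes the proof of Theorem \ref{thm:main}.

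\subsection{Proof of Theorem \ref{thm:ss} and Corollary \ref{cor:ex}}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are immediate. By \cite{BT}, the product $F\times[0,1]$ has conformal dimension $\dim_HF+1$ for every nonempty compact $F\subset\R^{n-1}$. Since conformal dimension is monotone under inclusion, (d) implies (a).

Assume (c). By Theorem \ref{thm:main}, after a rotation, some weak tangent $W$ contains $F\times\R$, where $F$ is compact and $\cH^d(F\times\R)>0$. By local self-similarity and the Arzel\`a--Ascoli theorem, every bounded part of $W$ is covered by finitely many compact sets that admit bi-Lipschitz embeddings into $E$. Let $W_1,\dots,W_p$ be such a cover of $F\times[0,1]$. For a nondegenerate closed interval $I\subset[0,1]$ with rational endpoints, put
\[F_{a,I}=\{y\in F:\{y\}\times I\subset W_a\}.\]
Baire's theorem, applied on each segment $\{y\}\times[0,1]$, shows that these countably many compact sets cover $F$. One of them therefore satisfies $\cH^d(F_{a,I}\times I)>0$. This product embeds in $E$, so its dimension is exactly $d$. Hence $\dim_HF_{a,I}=d-1$, which proves (d).

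We turn to Corollary \ref{cor:ex}. All the sets in it are Ahlfors regular; for limit sets this is due to Sullivan \cite{Sul}. Let $E$ be Ahlfors $d$-regular and not compressible. Then some weak tangent $W'$, which is again Ahlfors $d$-regular, contains a cylinder $Z$ of positive measure. At a density point $z$ of $Z$ in $W'$, the set $W'\cap B(z,r)$ lies within distance $o(r)$ of $Z$. Blowing up at $z$ and passing to a diagonal sequence, we obtain a weak tangent $W$ of $E$ that is itself a cylinder, say $W=F\times\R$.

If $E$ has bounded turning, then so does $W$. If also $d>1$, then $F$ has more than one point, and so it contains a nondegenerate continuum. Thus $W$ has topological dimension at least $2$. In case (1), this contradicts $\dim_HW=d<2$. In case (2), the set $W$ is a countable union of compact sets that embed in the Menger sponge. Its topological dimension is then at most $1$, which is again a contradiction.

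In case (3), let $\Gamma$ be the group, and let $S_i(y)=(y-x_i)/r_i$ be the similarities defining $W$. The points $(x_i,r_i)$ of the upper half-space lie at bounded hyperbolic distance from the convex hull of $E$. By cocompactness, there are $\gamma_i\in\Gamma$ such that $S_i\circ\gamma_i$ subconverges to a M\"obius map. Hence $W\cup\{\infty\}$ is a M\"obius image of $E$.

Let $\Sigma$ be the smallest round sphere containing $E$. Since $W$ is invariant under a line of translations, the closed group of M\"obius maps of $\Sigma$ that preserve $E$ is not discrete. A non-elementary closed group of M\"obius maps of $\Sigma$ whose limit set lies in no smaller sphere is either discrete or contains all orientation-preserving M\"obius maps of $\Sigma$ \cite[Section 4.4]{CG}. Therefore $E=\Sigma$.

\subsection{Proof of Theorem \ref{thm:bm}}

Let $E=B([0,1])$. We show that there is $\eps>0$ such that, almost surely, $N_\eps(x,k)>k/2$ for all $x\in E$ and all large $k$. Passing to a subset of $E$ only increases $\lambda_E$, so the theorem then follows from Lemma \ref{lemm:drop}. The argument is a weighted form of Kac's moment method.

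Let $q\ge16$ be a large even integer and $\eps=1/q$. Fix $k\ge1$, a point $x\in\R^n$, a set $J\subset\{1,\dots,k\}$ with $\#J\ge k/2$, and unit vectors $e_j$ for $j\in J$. Consider the balls
\[D_{j,l}=\overline B\big(x+2^{-j}(l/q)e_j,\ 4\cdot2^{-j}/q\big),\qquad j\in J,\quad q/2<l\le q.\]
Their number is $N\ge kq/4$. We estimate the probability $\pi$ that Brownian motion, run for all time, hits every one of them.

Since $n\ge3$, Brownian motion started at $z$ hits $\overline B(y,\rho)$ with probability at most $\min\{1,\rho/|z-y|\}$; see \cite[Chapter 3]{MP}. Put $a(z)=|z-x|+2^{-k}$ and $H(z)=a(z)^{-1/2}$. For fixed $j$, the centers are equally spaced on a line, so $\sum_l\mathbb P_z(\text{hit }D_{j,l})\lesssim\log q$. If $2^{-j}\le a(z)/8$, the same sum is $\lesssim2^{-j}/a(z)$. Also $1/2\le H\lesssim2^{j/2}$ on $D_{j,l}$. Consequently, for every $z$,
\[\sum_{j,l}\mathbb P_z(\text{hit }D_{j,l})\sup_{D_{j,l}}H\lesssim\log q\sum_{j\in\Z}2^{j/2}\min\Big\{1,\frac{2^{-j}}{a(z)}\Big\}\lesssim H(z)\log q.\]
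Write this bound as $\Lambda H(z)$, where $\Lambda=C(n)\log q\ge1$.

Let $U_p(z)$ be the sum, over all ordered $p$-tuples of the balls, of the probability that Brownian motion started at $z$ visits them in that order. Set $U_0=1$. The strong Markov property gives
\[U_p(z)\le\sum_{j,l}\mathbb P_z(\text{hit }D_{j,l})\sup_{D_{j,l}}U_{p-1}.\]
By induction, $U_p\le2\Lambda^pH\le2\Lambda^p2^{k/2}$ for $p\ge1$. If all the balls are hit, then every set of $p$ of them is visited in some order. Hence $\binom Np\pi\le2\Lambda^p2^{k/2}$ for $0\le p\le N$. Multiplying by $(2\Lambda)^{-p}$ and summing over $p$, we obtain
\[\pi\le4\cdot2^{k/2}\Big(1+\frac1{2\Lambda}\Big)^{-N}\le4\cdot2^{k/2}\exp\Big(-\frac{c(n)\,kq}{\log q}\Big).\]

Now let $x$ range over a $(2^{-k}/q)$-net of the ball of radius $k$ about the origin. Let $J$ range over all sets as above, and let each $e_j$ range over a $(1/q)$-net of the unit sphere. The number of choices is at most $(C(n)q)^{2nk}$. For large $q$, the union bound is summable in $k$. Almost surely, then, for all large $k$ no such family of balls is hit in full.

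Finally, suppose that $k\ge\max_{y\in E}|y|$ and that $N_\eps(x',k)\le k/2$ for some $x'\in E$. Let $J$ be the set of $j\le k$ with $\lambda_E(x',2^{-j})\le1/q$. Approximate $x'$ and the corresponding directions by points of the nets. Each center is then within $3\cdot2^{-j}/q$ of $E$, so all the balls are hit. This is impossible for large $k$, and the proof is complete.

\subsection{Proof of Theorem \ref{thm:first}}

Let $Q=[0,1]^n$ and $\delta_1=\delta/6$. For distinct $x,y\in Q$, put
\[h(x,y)=\log\frac{d_Y(g(x),g(y))}{|x-y|},\qquad H_j(x)=\inf_{z\in Q\setminus\{x\}}\Big(h(x,z)+t\big|\log(2^j|x-z|)\big|\Big).\]
The hypothesis on $g$ says that $|h(x,y)-h(x,z)|\le t\big(1+\big|\log(|x-y|/|x-z|)\big|\big)$. It follows that
\begin{equation}\label{eq:H}
|H_j(x)-h(x,y)|\le t\big(1+\big|\log(2^j|x-y|)\big|\big),\qquad|H_j(x)-H_{j-1}(x)|\le t\log2.
\end{equation}
Moreover,
\begin{equation}\label{eq:H2}
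H_j(x)-H_j(x')=O(t)\qquad\text{if }j\ge2\text{ and }|x-x'|\le2^{-j}.
\end{equation}
To see this, choose $y\in Q$ with $|x-y|=2^{1-j}$ and compare both terms with $h(y,x)=h(y,x')+O(t)$.

Let $L$ be large and $m=2^L$. Set $\varphi_j=0$ for $j<L+2$, and
\[\varphi_j=\frac{H_{j-L}-H_j}{tL}-\delta_1\qquad(j\ge L+2).\]
By \eqref{eq:H}, these functions take values in $[-1,1]$.

To verify \eqref{eq:prog}, let $x_1,\dots,x_m$ be an $m$-progression in $Q$ of step $r=2^{-j}$, where $j\ge L+2$. Let $y_1=x_1,\,y_2,\dots,y_m=x_m$ be equally spaced on a segment, so that $y_i\in Q$ and $|y_i-x_i|\le r/2$. By \eqref{eq:H} and \eqref{eq:H2},
\[a_i:=h(y_i,y_{i+1})-h(y_1,y_m)=H_j(x_i)-H_{j-L}(x_i)+O(t)=O(tL)\qquad(1\le i<m).\]
The triangle inequality in $Y$ says that the average of the numbers $e^{a_i}$ is at least $1$. When $tL$ is small, the average of the $a_i$ is therefore at least $-O(t^2L^2)$. Consequently,
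\[\frac1m\sum_{i=1}^m\varphi_j(x_i)\le O\Big(tL+\frac1L\Big)+\frac1m-\delta_1.\]
The right side is negative if we first choose $L$ large and then $t_0$ small.

The sum defining the exponent in Theorem \ref{thm:qc} telescopes. By \eqref{eq:H} and \eqref{eq:H2}, it satisfies $\sum_{j\le k}\varphi_j(x)\ge-H_k(x)/t-\delta_1k-C_g$, with $C_g$ independent of $x$ and $k$. Apply that theorem with $\delta_1$ and $\tau=t/\log2$, decreasing $t_0$ if necessary. We obtain an $e^{Ct}$-quasiconformal map $f$ with
\[\diam f(B(x,2^{-k}))\le C'2^{-k}e^{H_k(x)+2\delta_1tk}.\]
By \eqref{eq:H}, this gives $|f(x)-f(y)|\le C''d_Y(g(x),g(y))\,|x-y|^{-3\delta_1t}$ on $Q$. For $t\le1/2$, the map $g$ is H\"older continuous with exponent $1/2$. Hence $|f(x)-f(y)|$ is at most a constant times $d_Y(g(x),g(y))^{1-6\delta_1t}$. Since $6\delta_1=\delta$, this proves Theorem \ref{thm:first}.

\begin{thebibliography}{99}

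\bibitem{Alb} G.~Alberti. Rank one property for derivatives of functions with bounded variation. \textit{Proc. Roy. Soc. Edinburgh Sect. A}, 123:239--274, 1993.

\bibitem{Ast} K.~Astala. Area distortion of quasiconformal mappings. \textit{Acta Math.}, 173:37--60, 1994.

\bibitem{BHL} I.~Binder, H.~Hakobyan, and W.-B. Li. Conformal dimension of the Brownian graph. \textit{Duke Math. J.}, 174, 2025. arXiv:2309.02350.

\bibitem{BT} C.~J. Bishop and J.~T. Tyson. Locally minimal sets for conformal dimension. \textit{Ann. Acad. Sci. Fenn. Math.}, 26:361--373, 2001.

\bibitem{BHS} M.~Bonk, J.~Heinonen, and E.~Saksman. Logarithmic potentials, quasiconformal flows, and $Q$-curvature. \textit{Duke Math. J.}, 142:197--239, 2008.

\bibitem{CG} S.~S. Chen and L.~Greenberg. Hyperbolic spaces. In \textit{Contributions to Analysis}, pages 49--87. Academic Press, 1974.

\bibitem{DE} G.~C. David and S.~Eriksson-Bique. Infinitesimal splitting for spaces with thick curve families and Euclidean embeddings. \textit{Ann. Inst. Fourier}, 74, 2024.

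\bibitem{DPR} G.~De Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \textit{Ann. of Math. (2)}, 184:1017--1039, 2016.

\bibitem{Fur} H.~Furstenberg. Ergodic fractal measures and dimension conservation. \textit{Ergodic Theory Dynam. Systems}, 28:405--422, 2008.

\bibitem{Hak} H.~Hakobyan. Conformal dimension: Cantor sets and Fuglede modulus. \textit{Int. Math. Res. Not.}, 2010:87--111, 2010.

\bibitem{KL} S.~Keith and T.~Laakso. Conformal Assouad dimension and modulus. \textit{Geom. Funct. Anal.}, 14:1278--1321, 2004.

\bibitem{Kov} L.~V. Kovalev. Conformal dimension does not assume values between zero and one. \textit{Duke Math. J.}, 134:1--13, 2006.

\bibitem{MT} J.~M. Mackay and J.~T. Tyson. \textit{Conformal Dimension: Theory and Application}. University Lecture Series 54. Amer. Math. Soc., 2010.

\bibitem{MiT1} J.~Miller and Y.~Tian. The conformal dimension of the Brownian sphere is two. arXiv:2603.24473, 2026.

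\bibitem{MiT2} J.~Miller and Y.~Tian. The conformal dimension of the Brownian tree is one. arXiv:2604.25769, 2026.

\bibitem{MP} P.~M\"orters and Y.~Peres. \textit{Brownian Motion}. Cambridge University Press, 2010.

\bibitem{Pan} P.~Pansu. Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative. \textit{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 14:177--212, 1989.

\bibitem{Rei} H.~M. Reimann. Ordinary differential equations and quasiconformal mappings. \textit{Invent. Math.}, 33:247--270, 1976.

\bibitem{Rom} M.~Romney. Graphs that are not minimal for conformal dimension. arXiv:2412.15016, 2024.

\bibitem{RS} E.~Rossi and V.~Suomala. Fractal percolation and quasisymmetric mappings. \textit{Int. Math. Res. Not.}, 2021.

\bibitem{Sul} D.~Sullivan. The density at infinity of a discrete group of hyperbolic motions. \textit{Publ. Math. Inst. Hautes \'Etudes Sci.}, 50:171--202, 1979.

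\bibitem{Tuk} P.~Tukia. Hausdorff dimension and quasisymmetric mappings. \textit{Math. Scand.}, 65:152--160, 1989.

\bibitem{Tys} J.~T. Tyson. Sets of minimal Hausdorff dimension for quasiconformal maps. \textit{Proc. Amer. Math. Soc.}, 128:3361--3367, 2000.

\bibitem{Tys26} J.~T. Tyson. Quasiconformal and Sobolev distortion of dimension. arXiv:2603.11217, 2026.

\bibitem{TW} J.~T. Tyson and J.-M. Wu. Quasiconformal dimensions of self-similar fractals. \textit{Rev. Mat. Iberoam.}, 22:205--258, 2006.

\bibitem{Vai} J.~V\"ais\"al\"a. \textit{Lectures on $n$-Dimensional Quasiconformal Mappings}. Lecture Notes in Mathematics 229. Springer, 1971.

\end{thebibliography}

\end{document}
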